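\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\ms}{\mathscr}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\begin{document}
\title{Moishezon fourfolds homeomorphic to $\mathbb{CP}^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we prove that a Moishezon fourfold homeomorphic to $\CP^4$ is biholomorphic to $\CP^4$. This is the four-dimensional case of a conjecture stated by Nakamura in 1991. In arbitrary dimension we show that a Moishezon manifold homeomorphic to $\CP^n$ has big anticanonical bundle, and that it is $\CP^n$ as soon as its tangent bundle is semistable. The proofs start from an elimination of the base locus of the multiples of a root of the canonical bundle, and use the fact that these linear systems contract no divisor.
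\end{abstract}
\maketitle

\section{Introduction}
Hirzebruch--Kodaira \cite{HK57} and Yau \cite{Yau77} showed that a compact K\"ahler manifold homeomorphic to $\CP^n$ is biholomorphic to $\CP^n$. Some hypothesis on the complex structure is needed; see the recent construction \cite{LXX26} on $\CP^6$. Nakamura \cite{Nak91} stated the following conjecture, which he called $(MP_n)$:
\begin{quote}
\emph{A Moishezon manifold homeomorphic to $\CP^n$ is biholomorphic to $\CP^n$.}
\end{quote}
For $n=3$ this is a theorem of Koll\'ar \cite[5.3.5]{Kol91} and Nakamura \cite{Nak87}; see also Peternell \cite{Pet85}. In higher dimensions, including dimension four, the results of Nakamura \cite{Nak91} assume that the big generator $L$ of the Picard group has enough sections. To our knowledge the conjecture has remained open for every $n\ge 4$. The difficulty is that $L$ need not be nef. When $n\ge4$ the base locus of its multiples may contain surfaces, so $H^2(L)$ may be non-zero, and the Riemann--Roch formula does not produce even one section.

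In this paper we prove the conjecture for $n=4$. More precisely, let $X$ be a Moishezon manifold homeomorphic to $\CP^n$, $n\ge3$. We show that
(i) the anticanonical bundle of $X$ is big (Theorem \ref{thm:gt}),
(ii) if the tangent bundle of $X$ is semistable, then $X\simeq\CP^n$ (Theorem \ref{thm:ss}),
(iii) if it is not semistable, then its maximal destabilizing subsheaf is a foliation with algebraic leaves whose rank $r$ satisfies $3\le r\le n-2$ (Theorem \ref{thm:alln}).
There is no such $r$ when $n\le4$, and hence
(iv) $X\simeq\CP^4$ if $n=4$ (Theorem \ref{thm:main}).
For (iv) it is enough that $X$ is simply connected and has the integral cohomology ring of $\CP^4$. For $n\ge5$ we do not settle the conjecture, but only reduce it to excluding the foliations in (iii).

The proof has some features in common with Honda's study \cite{Hon10} of Moishezon twistor spaces on $4\CP^2$. The anticanonical bundle of such a space has a square root, and every real divisor belongs to a multiple of this root. Honda eliminates the base locus of the anticanonical system, and uses this rank one property to see that the resulting map contracts no divisor of the twistor space. He then determines the structure of the space from a pencil of surfaces through the base curves and from the reducible members of the linear systems. Our manifold $X$ has the same rank one property, with $L$ as the root of the canonical bundle.

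In Section \ref{s:root} we determine the first two Chern classes of $X$ and eliminate the base locus of $|mL|$. In Section \ref{s:can} we exclude the case that $K_X$ is big. The point is that the pluricanonical map would be an isomorphism outside a subset of codimension three in the canonical model. So the Miyaoka--Yau equality passes from $X$ to that model, and the uniformization theorem of \cite{GKPT19} applies.

In Section \ref{s:jet} we treat the semistable case. Here we do not know that the anticanonical ring is finitely generated, so no single projective model is available. We use instead a sequence of models on which the jet bundle of $L$ is more and more nearly semistable, and K\"ahler metrics on them which stay uniformly equivalent on a fixed compact set. The jet bundle then has Hermitian metrics of arbitrarily small curvature in $L^2$. This gives a rational curve on which it is trivial, and from this curve we obtain $n+1$ sections of $L$. In Section \ref{s:fol} we treat the unstable case. We study the leaves of the destabilizing foliation when they are curves or surfaces, and the reducible and multiple members of the pencil which they form when they are divisors.

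We should mention some other ideas which we borrow. Up to duality and a twist, the jet bundle is the canonical extension of Tian \cite{Tia92}. It is used in \cite{GKP20} to characterize quotients of $\CP^n$ among projective varieties with nef anticanonical class. Big anticanonical classes are treated in \cite{IJZ25,Jin26}, for projective varieties and under K-stability assumptions. Proposition \ref{prop:triv} is close in spirit to \cite{BdS09}. The divisor in Proposition \ref{prop:leaf} is the boundary of the log leaf of Araujo--Druel \cite{AD13}, and the bounds in Section \ref{s:fol} are known when $L$ is ample \cite{ADK08}.

\vspace{3mm}
\noindent
{\bf Notations and Conventions.}
Manifolds are connected, and Moishezon manifolds are compact. We write line bundles additively and use the same letter for a line bundle and its first Chern class. A \emph{model} of $X$ is a projective manifold with a bimeromorphic morphism to $X$. A rational curve $f:\CP^1\to X$ is \emph{free} if $f^*T_X$ is globally generated. The volume of a $\mathbb Q$-divisor $D$ is denoted by $\vol(D)$.

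\section{The root of the canonical bundle and its linear systems}\label{s:root}

\subsection{The Chern classes}
We first collect the consequences of the topological assumption. The computations are those of the K\"ahler case \cite{HK57,Fuj80,LW90}.

\begin{proposition}\label{prop:top}
Let $X$ be a Moishezon manifold of dimension $n\ge3$. Suppose that $X$ is homeomorphic to $\CP^n$, or that $n=4$ and $X$ is simply connected with the integral cohomology ring of $\CP^4$. Then
\begin{enumerate}
\item[(i)] $X$ is simply connected, and $\Pic X\simeq\mathbb Z$ is generated by a big line bundle $L$,
\item[(ii)] $K_X=(n+1)L$ or $K_X=-(n+1)L$,
\item[(iii)] $c_1(X)^2-2c_2(X)=(n+1)L^2$ in $H^4(X,\mathbb Q)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The Hodge decomposition and the Hodge symmetry hold on $X$ \cite{DGMS75}. As no Betti number exceeds one, we have $h^{p,q}=0$ for $p\ne q$, and $h^{p,p}=1$. Hence $\chi(\Omega_X^p)=(-1)^p$ and $\Pic X\simeq H^2(X,\mathbb Z)\simeq\mathbb Z$. A Moishezon manifold carries a big line bundle, so one of the two generators is big. This proves (i). Write $c_1(X)=\lambda L$.

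Suppose that $X$ is homeomorphic to $\CP^n$. By Novikov's theorem \cite{Nov65} its rational Pontryagin class is $(1+L^2)^{n+1}$, which gives (iii). By the invariance of $w_2$ we have $\lambda=n+1+2s$ with $s\in\mathbb Z$. The Riemann--Roch formula reads
$$
1=\chi(\ms O_X)=\int_X e^{\lambda L/2}\Big(\frac{L/2}{\sinh (L/2)}\Big)^{n+1}=\pm\binom{n+s}{n}.
$$
So $s=0$ or $s=-n-1$, which is (ii).

In the other case the signature is $\sum_p\chi(\Omega_X^p)=1$, so that $L^4=1$. Write $c_2(X)=bL^2$. We have $c_4=5$, and the Riemann--Roch formula gives
$$
\chi(\Omega^1_X)=4\chi(\ms O_X)-\frac{2c_4+c_1c_3}{12},\qquad
720\chi(\ms O_X)=-c_4+c_1c_3+3c_2^2+4c_1^2c_2-c_1^4 .
$$
These mean $c_1c_3=50$ and $(3b+2\lambda^2)^2=7\lambda^4+2025$. Among the divisors $\lambda$ of $50$ only $\pm5$ make the right-hand side a square, and then $b=10$. This gives (ii) and (iii).
\end{proof}

In the rest of the paper $X$ denotes any Moishezon manifold of dimension $n\ge3$ satisfying (i)--(iii).

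\subsection{Elimination of the base locus}
\begin{proposition}\label{prop:elim}
There exist a model $\pi:W\to X$, an analytic subset $\Gamma\subset X$ of codimension at least two, and an integer $a>0$ with the following properties. The map $\pi$ is an isomorphism over $U:=X\setminus\Gamma$, and
\begin{align}\label{AE}
\pi^*(aL)\sim A+E,
\end{align}
where $A$ is very ample and $E$ is an effective divisor supported on $\pi^{-1}(\Gamma)$. Both $U$ and $W$ are simply connected.
\end{proposition}

\begin{proof}
A model exists by Moishezon's theorem \cite{Moi66}. Let $\Gamma$ be the set over which $\pi$ is not an isomorphism, and $A$ a general very ample divisor on $W$. Then $\pi_*A$ is a non-zero effective divisor, so it belongs to $|aL|$ for some $a>0$. We put $E:=\pi^*\pi_*A-A$. Removing $\Gamma$ does not change the fundamental group of $X$, and $\pi_1(U)\to\pi_1(W)$ is surjective.
\end{proof}

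We identify $U$ with $\pi^{-1}(U)$. By \eqref{AE}, if $m$ is a positive multiple of $a$, then $|mL|$ has no base point on $U$ and embeds $U$. In particular it has no fixed component and contracts no divisor of $X$.

For a $\mathbb Q$-divisor $D$ on $X$ or on a model, we define $\deg D$ by the condition that the image of $D$ in $X$ is equivalent to $(\deg D)L$. The degree of a torsion free sheaf is that of its determinant, and slopes and semistability on $X$ refer to this degree. For example $T_X$ has slope $\pm(n+1)/n$. On $W$ the function $\deg$ is a class in $N_1(W)$ which is non-negative on effective divisors, that is, a movable class in the sense of \cite{CP19}. Saturated subsheaves of $T_X$ and of $T_W$ correspond to each other by restriction to $U$, and this preserves degrees.

\section{Analysis of the pluricanonical map}\label{s:can}

In this section we suppose $K_X=(n+1)L$ and derive a contradiction. Under this assumption $W$ is of general type. So its canonical ring, which is also that of $X$, is finitely generated \cite{BCHM10}. Let $X^c$ be the canonical model and $\phi:X\dashrightarrow X^c$ the natural map. We fix a multiple $m$ of $a$ such that $mK_{X^c}$ is very ample and $\phi$ is given by $|mK_X|$.

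Let $X^0\subset X$ be the Zariski open set on which $\phi$ is holomorphic and locally biholomorphic. It contains $U$. Since $\phi$ is bimeromorphic, it maps $X^0$ isomorphically onto a Zariski open subset of $X^c$.

\begin{proposition}\label{prop:codim3}
The variety $X^c$ has only terminal singularities, and $X^c\setminus\phi(X^0)$ has codimension at least three.
\end{proposition}

\begin{proof}
Take a model $p:V\to X$ such that $q:=\phi\circ p$ is a morphism, and let $mN$ be the fixed part of $p^*|mK_X|$. Then
$$
K_V=q^*K_{X^c}+K_{V/X}+N,
$$
and the effective divisor $K_{V/X}+N$ is $q$-exceptional because $X^c$ is the canonical model of $V$. So every $p$-exceptional divisor is $q$-exceptional. The converse holds because $\phi$ contracts no divisor. For such a prime divisor $G$ the discrepancies satisfy
\begin{align}\label{discr}
a(G,X^c)=a(G,X)+\ord_GN,\qquad a(G,X)\ge1,\quad \ord_GN\ge0 .
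\end{align}
Hence $X^c$ is terminal, and in particular it is smooth in codimension two.

Let $T\subset X^c$ be any irreducible subvariety of codimension two. We choose $V$ so that it contains the exceptional divisor $G$ of the blowup of $X^c$ at the generic point of $T$. Then $a(G,X^c)=1$, and \eqref{discr} forces $\ord_GN=0$. So if $y\in G$ is general, then $x:=p(y)$ is not a base point of $|mK_X|$, and $\phi(x)=q(y)$ is a point of $T$ at which $X^c$ is smooth. Near $x$ the Jacobian of $\phi$ has no zero outside $\Gamma$, and therefore no zero at all. Thus $x\in X^0$, and $T$ meets $\phi(X^0)$. As $T$ was arbitrary, the claim follows.
\end{proof}

\begin{theorem}\label{thm:gt}
We have $K_X=-(n+1)L$.
\end{theorem}

\begin{proof}
Suppose not. By Proposition \ref{prop:codim3}, the intersection of $n-2$ general members of $|mK_{X^c}|$ is a compact surface contained in $\phi(X^0)\simeq X^0$. Proposition \ref{prop:top} gives $2(n+1)c_2(X)=nc_1(X)^2$. Evaluating this on the surface, we obtain
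$$
\big(2(n+1)c_2(X^c)-nc_1(X^c)^2\big)\cdot K_{X^c}^{n-2}=0.
$$
By \cite[Theorem 1.2]{GKPT19}, if a projective variety with terminal singularities and ample canonical divisor satisfies this equality, then it has a finite cover $Y$, \'etale in codimension one, which is a smooth compact ball quotient. By purity the cover $Y\to X^c$ is \'etale over $\phi(U)$, which is simply connected. So $Y\simeq X^c$. But then $\pi_1(U)$ surjects onto the infinite group $\pi_1(Y)$, a contradiction.
\end{proof}

\section{The jet bundle in the semistable case}\label{s:jet}

From now on $K_X=-(n+1)L$. Let $J$ be the bundle of $1$-jets of sections of $L$, and put $\ms A:=J^*\otimes L$. We have the exact sequences
\begin{align}\label{jet}
0\lra\Omega^1_X\otimes L\lra J\lra L\lra0,\qquad
0\lra\ms O_X\lra\ms A\lra T_X\lra0 .
\end{align}
A splitting of these would be a holomorphic connection on $L$. There is none, because $\pi^*L$ is big on the projective manifold $W$. Throughout this section we suppose that $T_X$ is semistable.

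\begin{proposition}\label{prop:J}
We have $c_1(J)=0$ and $\ch_2(J)=0$, and $J$ is semistable.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:top} (iii), $\ch(\ms A)$ agrees with $(n+1)e^{L}$ up to $H^4$. This gives the first claim.

If $J$ is not semistable, then $\ms A$, which has slope one, has a subsheaf $\ms G$ of rank $\rho\le n$ and degree at least $\rho+1$. The kernel of $\ms G\to T_X$ lies in $\ms O_X$, so the image has degree at least $\rho+1$. Let $r\le\rho$ be the rank of the image. The semistability of $T_X$ gives $\rho+1\le r(n+1)/n$, and hence $r=\rho=n$ and the image has degree $n+1$. So $\ms G\to T_X$ is an isomorphism outside a subset of codimension two. Its inverse splits \eqref{jet} there, and hence everywhere by Hartogs' theorem. This is a contradiction.
\end{proof}

\subsection{Polarizations which approximate $L$}
Put $v:=\vol(\pi^*L)>0$. Let $s_0,\dots,s_N\in H^0(X,aL)$ be the sections which come from a basis of $H^0(W,A)$ by \eqref{AE}. They define the K\"ahler form $\omega_0:=\frac1a\,dd^c\log\sum|s_j|^2$ on $U$, where $dd^c=\frac{i}{2\pi}\partial\bar\partial$.

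\begin{proposition}\label{prop:pol}
Let $K\subset U$ be a compact set and $\tau\in(0,1/n)$ a rational number. There exist a model $\pi':W'\to X$ which factors through $W$ and is an isomorphism over $U$, an ample $\mathbb Q$-divisor $P$ on $W'$, and a K\"ahler form $\omega$ in the class of $P$, such that
\begin{enumerate}
\item[(i)] $\pi'^*L-P$ is $\mathbb Q$-linearly equivalent to an effective $\mathbb Q$-divisor supported on $\pi'^{-1}(\Gamma)$,
\item[(ii)] $(1-\tau^2)v\le P^n\le v$,
\item[(iii)] $\frac12\omega_0\le\omega\le2\omega_0$ on $K$.
\end{enumerate}
\end{proposition}

\begin{proof}
For a multiple $m$ of $a$, let $W'\to W$ be a succession of blowups with centers over $\Gamma$ which eliminates the base locus of $|m\pi^*L|$, and let $mH$ be the free part. By Fujita's approximation theorem \cite[Theorem 11.4.11]{Laz04} we can choose $m$ so that $(1-\tau^2)v<H^n$. Subtracting a small effective exceptional $\mathbb Q$-divisor from the pullback of $A/a$, we get an ample $\mathbb Q$-divisor $A'$ on $W'$. Both $H$ and $A'$ satisfy (i). Hence $P:=(1-\epsilon)H+\epsilon A'$ is ample and satisfies (i) and (ii) for small rational $\epsilon>0$.

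Let $\{\sigma_i\}$ be a basis of $H^0(X,mL)$. For $t>0$ we put
$$
\theta_t:=\frac1m\,dd^c\log\Big(\sum|\sigma_i|^2+t\big(\sum|s_j|^2\big)^{m/a}\Big).
$$
The argument of the logarithm is the sum of the squared absolute values of sections which span $H^0(X,mL)$. So $\theta_t$ extends to a smooth semipositive form on $W'$ in the class of $H$. As $t\to\infty$ it converges to $\omega_0$ uniformly on $K$. If $\omega'$ is a K\"ahler form in the class of $A'$, then $\omega:=(1-\epsilon)\theta_t+\epsilon\omega'$ satisfies (iii) for large $t$ and small $\epsilon$.
\end{proof}

The pullback of $J$ need not be semistable with respect to $P$, because a subsheaf can gain degree along the exceptional divisors. The next proposition bounds this gain uniformly.

\begin{proposition}\label{prop:slope}
There is a constant $C$, independent of the data in Proposition \ref{prop:pol}, such that $c_1(\ms G)\cdot P^{n-1}\le C\tau$ for every subsheaf $\ms G\subset\pi'^*J$.
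\end{proposition}

\begin{proof}
We use two known inequalities. The first is the orthogonality estimate \cite[Theorem 4.1]{BDPP13}, \cite[Theorem 11.4.21]{Laz04}. It says that $\big((\pi'^*L-P)\cdot P^{n-1}\big)^2$ is at most a constant multiple of $v-P^n$, with a constant depending only on $W$ and $\pi^*L$. By (ii) it gives a constant $C_1$ with
\begin{align}\label{orth}
\pi'^*L\cdot P^{n-1}\le v+C_1\tau .
\end{align}

The second is Siu's inequality $\vol(D_1-D_2)\ge D_1^n-nD_1^{n-1}\cdot D_2$ for nef $\mathbb Q$-divisors $D_1$ and $D_2$ \cite[Example 2.2.33]{Laz04}. Let $M$ be a nef divisor of degree $d>0$ on a model which dominates $W'$, and denote the pullback of $P$ by the same letter. By (i), the divisor $P-(\tau/d)M$ has degree $1-\tau$. Sections of its multiples give sections on $X$, so its volume is at most $(1-\tau)^nv$. Therefore
$$
\frac{n\tau}{d}\,M\cdot P^{n-1}\ge\big(1-\tau^2-(1-\tau)^n\big)v\ge n\tau(1-n\tau)v,
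$$
and we obtain
\begin{align}\label{siu}
M\cdot P^{n-1}\ge(1-n\tau)\,v\deg M .
\end{align}

Now choose $l>0$ such that $\wedge^g\pi^*J^*\otimes\ms O_W(lA)$ is globally generated for all $g$, and put $c:=la$. By \eqref{AE}, the global sections of $\wedge^gJ^*\otimes\ms O_X(cL)$ generate this bundle over $U$. We may suppose that $\ms G$ is saturated, of rank $g>0$. Then $\det\ms G\to\wedge^g\pi'^*J$ does not vanish in codimension one. Composing it with the above sections, we get a subsystem of $|c\,\pi'^*L-\det\ms G|$ whose base locus has an image of codimension at least two in $X$. So on a suitable model dominating $W'$ we can write
$$
c\,\pi'^*L-\det\ms G\sim M+M',
$$
where $|M|$ is free and $M'$ is effective of degree zero. Since $\pi'_*\ms G$ is a subsheaf of the semistable bundle $J$, we have $\deg\ms G\le0$, and hence $\deg M\ge c$. By \eqref{orth} and \eqref{siu},
$$
c_1(\ms G)\cdot P^{n-1}\le c(v+C_1\tau)-c(1-n\tau)v=c(C_1+nv)\tau . \qedhere
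$$
\end{proof}

\subsection{Finding a rational curve on which $J$ is trivial}
\begin{proposition}\label{prop:curve}
There is a non-constant map $f:\CP^1\to U$ such that $f^*J$ is trivial. For such a map $f^*T_X$ is ample.
\end{proposition}

\begin{proof}
As $\deg K_W<0$, the divisor $K_W$ is not pseudoeffective, and $W$ is uniruled \cite[Corollary 0.3]{BDPP13}. Take a free rational curve in $W$ which meets $U$. Its image in $X$ is also free, because $T_W\to\pi^*T_X$ is an isomorphism on $U$. So the local deformation space of this map to $X$ is smooth, and the evaluation map is a submersion. Since $\Gamma$ has codimension at least two, a general deformation misses $\Gamma$. Thus we obtain a family of non-constant maps $f_b:\CP^1\to U$, parametrized by a neighborhood of a closed ball $B$, whose evaluation map is a submersion. Let $K\subset U$ be the image of $\CP^1\times B$. We fix $B$ and $K$, and apply Proposition \ref{prop:pol} with small $\tau$.

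Let $\mu_0\ge\dots\ge\mu_n$ be the slopes of the Harder--Narasimhan quotients of $\pi'^*J$ with respect to $P$, each repeated according to the rank. Their sum is zero, so Proposition \ref{prop:slope} gives $|\mu_i|\le nC\tau$. Write $F_h$ for the curvature of a Hermitian metric $h$ on $\pi'^*J$. The Atiyah--Bott formula on compact K\"ahler manifolds, proved by Jacob \cite[Theorem 2]{Jac16}, states that
$$
\inf_h\int_{W'}|\Lambda_\omega F_h|^2\,\omega^n=\frac{\gamma_n}{P^n}\sum_i\mu_i^2,
$$
where $\gamma_n>0$ depends only on $n$. By the Chern--Weil formula, the difference between the squared $L^2$-norms of $F_h$ and of $\Lambda_\omega F_h$ is a multiple of $\ch_2(\pi'^*J)\cdot P^{n-1}$ with one factor $P$ removed, that is, of $\ch_2(\pi'^*J)\cdot P^{n-2}$. This is zero by Proposition \ref{prop:J}. As $P^n\ge v/2$, we can choose $h$ such that
$$
\int_{W'}|F_h|_\omega^2\,\omega^n\le C_2\tau^2,
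$$
with $C_2$ independent of $\tau$.

Because the evaluation map is a submersion, it sends a smooth measure on $\CP^1\times B$ to a measure bounded by a constant multiple of $\omega_0^n$ on $K$. Using also Proposition \ref{prop:pol} (iii) and the Cauchy--Schwarz inequality, we get
$$
\int_B\Big(\int_{\CP^1}|f_b^*F_h|\Big)db\le C_3\int_K|F_h|_{\omega_0}\,\omega_0^n\le C_4\tau ,
$$
where $C_3$ and $C_4$ are independent of $\tau$. So for small $\tau$ there is $b\in B$ with $\int_{\CP^1}|f_b^*F_h|<2\pi$. Curvature decreases in holomorphic subbundles, and hence $f_b^*J$ has no line subbundle of positive degree. As its degree is zero, it is trivial.

For the last claim, $f^*L$ has positive degree by \eqref{AE}, and $f^*T_X$ is a quotient of $f^*\ms A\simeq(f^*L)^{\oplus(n+1)}$.
\end{proof}

\subsection{Triviality of the jet bundle}
We pass from one curve to the whole of $X$ by means of ruled surfaces.

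\begin{proposition}\label{prop:ruled}
Let $p:S\to B$ be a morphism from a non-singular projective surface onto a non-singular curve whose general fiber is $\CP^1$. Let $\ms E$ be a vector bundle on $S$ with $c_1(\ms E)$ numerically trivial and $\ch_2(\ms E)=0$. If $\ms E$ is trivial on the general fiber, then it is the pullback of a vector bundle on $B$.
\end{proposition}

\begin{proof}
Let $\rho$ be the rank of $\ms E$. The sheaf $\ms V:=p_*\ms E$ is locally free of rank $\rho$, and $R^1p_*\ms E$ has finite length $\ell$. The Riemann--Roch formula on $S$ and the Leray spectral sequence give
$$
\rho\,\chi(\ms O_B)=\chi(\ms E)=\deg\ms V+\rho\,\chi(\ms O_B)-\ell,
$$
where $\deg$ is the usual degree on the curve $B$. So $\deg\ms V\ge0$. The map $p^*\ms V\to\ms E$ is generically an isomorphism, and the zero divisor of its determinant is numerically equivalent to $-\deg\ms V$ times a fiber. Hence this divisor is empty.
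\end{proof}

\begin{proposition}\label{prop:triv}
The bundle $J$ is trivial.
\end{proposition}

\begin{proof}
We regard the map $f$ of Proposition \ref{prop:curve} as a map to $W$, and put $x:=f(0)$. Consider the space of maps $\CP^1\to W$ which send $0$ to $x$. In its component through $f$, let $\ms M$ be the Zariski open set of maps which pull back $\pi^*J$ to a trivial bundle. Since $f^*T_W$ is ample, the image of the evaluation map $\ms M\times\CP^1\to W$ contains a non-empty Zariski open set $W^0$.

Let $D\subset W$ be any irreducible curve which meets $W^0$. Choose an irreducible curve in $\ms M\times\CP^1$ which dominates $D$, and an irreducible curve in $\ms M$ which contains its projection. Let $B$ be the non-singular projective model of the latter curve. Resolving the evaluation map on $B\times\CP^1$, we obtain a ruled surface $S\to B$ and a morphism $e:S\to W$ whose image contains $D$. By Propositions \ref{prop:J} and \ref{prop:ruled}, the bundle $e^*\pi^*J$ is a pullback from $B$. The section of $S\to B$ which comes from $B\times\{0\}$ is mapped to the point $x$, so $e^*\pi^*J$ is trivial. Thus $\pi^*J$ becomes trivial on a finite cover of $D$.

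We apply this to general complete intersection curves of $|A|$, and find that $\pi^*J$ is semistable with respect to $A$. By Simpson \cite[Theorem 2]{Sim92} and Uhlenbeck--Yau \cite{UY86}, a semistable bundle with $c_1=0$ and $\ch_2=0$ on a projective manifold is a successive extension of unitary flat bundles. As $W$ is simply connected, these are trivial and $H^1(\ms O_W)=0$. Hence $\pi^*J$ is trivial, and so is $J=\pi_*\pi^*J$.
\end{proof}

\begin{theorem}\label{thm:ss}
If $T_X$ is semistable, then $X$ is biholomorphic to $\CP^n$.
\end{theorem}

\begin{proof}
The bundle $\Omega^1_X\otimes L$ is semistable of slope $-1/n$, so it has no non-zero section. By \eqref{jet}, every section of $J$ is therefore the $1$-jet of a section of $L$. Proposition \ref{prop:triv} now shows that $h^0(L)=n+1$, and that the $1$-jets of these sections generate $J$ at every point. So $|L|$ defines a local biholomorphism $X\to\CP^n$. As $X$ is compact this is a covering map, and hence an isomorphism.
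\end{proof}

\section{The destabilizing foliation}\label{s:fol}

In this section we suppose that $T_X$ is not semistable. Let $\ms F\subset T_X$ be the maximal destabilizing subsheaf, $r$ its rank and $k$ its degree. Then $1\le r\le n-1$ and $k/r>(n+1)/n$, so that
\begin{align}\label{k}
k\ge r+1 .
\end{align}
We apply the results of \cite{CP19} on $W$, with the movable class $\deg$. The reflexive hull of $\wedge^2\ms F$ is zero or semistable of slope $2k/r$ \cite[Section 2]{CP19}, while all subsheaves of $T_X/\ms F$ have slope less than $k/r$. Hence the Lie bracket $\wedge^2\ms F\to T_X/\ms F$ vanishes, and $\ms F$ is a foliation. By \cite[Theorem 1.1]{CP19}, a foliation on a projective manifold which has positive minimal slope for a movable class has algebraic leaves. So there is a dominant meromorphic map $g:X\dashrightarrow Y$ to a projective manifold of dimension $n-r$, whose general fiber is the closure of a leaf.

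\subsection{Leaves of dimension one and two}
The inclusion of $\ms F$ defines a section $w$ of $\wedge^rT_X\otimes\ms O_X(-kL)$. Its zero set is the singular set $\Sing\ms F$. Let $\nu:\Lambda\to X$ be the normalization of the closure of a general leaf. As this leaf meets $U$, the line bundle $\nu^*L$ is big.

\begin{proposition}\label{prop:leaf}
There is a non-zero effective Weil divisor $\Delta$ on $\Lambda$ such that $-K_\Lambda\sim k\,\nu^*L+\Delta$.
\end{proposition}

\begin{proof}
Since $w$ is tangent to the leaf, it induces a meromorphic section of $-K_\Lambda-k\nu^*L$ on the smooth locus of $\Lambda$. Let $\Delta$ be the divisor of this section. We compute its coefficient along a prime divisor $D\subset\Lambda$ at a general point $y\in D$, and put $x:=\nu(y)$.

If $x\notin\Sing\ms F$, then $\nu$ identifies a neighborhood of $y$ with the local leaf through $x$, and the coefficient is zero.

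Suppose $x\in\Sing\ms F$. As $\nu$ is finite, $\nu|_D$ is an immersion at $y$. So there are functions $x_1,\dots,x_{r-1}$ near $x$ whose pullbacks $u_1,\dots,u_{r-1}$, together with a local equation $z$ of $D$, are coordinates on $\Lambda$ at $y$. After trivializing $L$, write the induced section as $\varphi\,\partial_{u_1}\wedge\dots\wedge\partial_{u_{r-1}}\wedge\partial_z$. The holomorphic vector field $\xi:=w(dx_1,\dots,dx_{r-1},\,\cdot\,)$ vanishes at $x$, and
\begin{align}\label{xi}
(\xi h)\circ\nu=\varphi\,\partial_z(h\circ\nu)
\end{align}
for every holomorphic function $h$ near $x$. We restrict this to the curve through $y$ on which the $u_i$ are constant. Among the functions $h$ vanishing at $x$, choose one for which the order $e$ of $h\circ\nu$ on this curve is minimal. Since $\xi h$ also vanishes at $x$, \eqref{xi} gives $e\le\ord\varphi+e-1$. So the coefficient of $D$ is positive.

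Thus $\Delta$ is effective, and it contains every prime divisor which is mapped into $\Sing\ms F$. It remains to find one such divisor. Let $\Theta$ be the polar divisor of the pullback by $g$ of a non-constant rational function on $Y$. Then $\Theta\in|mL|$ for some $m>0$, and outside $\Sing\ms F$ the support of $\Theta$ is a union of leaves. A general leaf is not contained in $\Theta$, so $\nu(\Lambda)\cap\Theta\subset\Sing\ms F$. Finally $\nu^*\Theta\ne0$, because $\nu^*L$ is big.
\end{proof}

\begin{proposition}\label{prop:r12}
We have $r\ge3$.
\end{proposition}

\begin{proof}
If $r=1$, then $\Lambda$ is a non-singular compact curve. Taking degrees on $\Lambda$ in Proposition \ref{prop:leaf}, we get $2\ge k+1$, which contradicts \eqref{k}.

Suppose $r=2$, and let $\rho:S\to\Lambda$ be the minimal resolution. Being a non-singular Moishezon surface, $S$ is projective. The divisor $K_\Lambda+\Delta$ is Cartier, and we define $\Delta_S$ by $K_S+\Delta_S=\rho^*(K_\Lambda+\Delta)$. As $K_S$ is $\rho$-nef, the negativity lemma shows that $\Delta_S$ is effective. Hence
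$$
-K_S\sim kL_S+\Delta_S,\qquad \Delta_S\ne0,
$$
where the pullback $L_S$ of $L$ is big. So $S$ has negative Kodaira dimension, and it either has a ruling or is $\CP^2$. In the former case, intersecting with a general fiber gives $2\ge k$. In the latter case, intersecting with a line gives $3\ge k+1$. Both contradict \eqref{k}.
\end{proof}

\subsection{Reducible and multiple members of the pencil}
Next we consider the case $r=n-1$. Then $Y$ is a curve, and it is $\CP^1$ because $W$ has no holomorphic $1$-form. We write $g=s/t$, where $s,t\in H^0(X,mL)$ have no common component. The members $D_\lambda$, $\lambda\in\CP^1$, of this pencil are the fibers of $g$, and the general one is irreducible.

\begin{proposition}\label{prop:pencil}
Suppose $r=n-1$. Then every $D_\lambda$ is a multiple $m_\lambda D'_\lambda$ of a prime divisor, and $m_\lambda>1$ for at most two values of $\lambda$.
\end{proposition}

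\begin{proof}
Suppose that some $D_\lambda$ has two distinct components $G_1$ and $G_2$. Let $h_i\in H^0(X,d_iL)$ be an equation of $G_i$, and consider the meromorphic function $u:=h_1^{d_2}/h_2^{d_1}$. Local sections $\xi$ of $\ms F$ are tangent to $G_1$ and $G_2$, so $\xi(u)/u$ is holomorphic. This defines a homomorphism $\ms F\to\ms O_X$, which is zero because $\ms F$ is semistable of positive slope. Hence $u$ is constant on general fibers of $g$, and is the pullback of a rational function on $\CP^1$. Such a pullback cannot have a zero along $G_1$ and a pole along $G_2$, since they lie in the same fiber. This proves the first claim.

Suppose next that $m_{\lambda_i}>1$ for three points $\lambda_1,\lambda_2,\lambda_3$. There is a connected finite Galois cover $B\to\CP^1$, branched exactly at these points, with ramification indices $m_{\lambda_i}$ \cite{Fox52}. Let $X'\subset X$ be the complement of the base locus $\{s=t=0\}$. It is simply connected. The normalization of $X'\times_{\CP^1}B$ is connected, because the general fiber of $g$ is irreducible. It is unramified over $X'$, because a local coordinate at $\lambda_i$ pulls back to $X'$ locally as an $m_{\lambda_i}$-th power. As $B\to\CP^1$ has degree greater than one, this is a contradiction.
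\end{proof}

\begin{proposition}\label{prop:corank}
We have $r\le n-2$.
\end{proposition}

\begin{proof}
Suppose $r=n-1$. The section $s\,dt-t\,ds$ of $\Omega^1_X\otimes\ms O_X(2mL)$ has kernel $\ms F$, and the divisorial part of its zero set is $\sum_\lambda(m_\lambda-1)D'_\lambda$. By Proposition \ref{prop:pencil} this divisor has degree
$$
\sum_\lambda\Big(m-\frac m{m_\lambda}\Big)\le2(m-1).
$$
So $T_X/\ms F$ has degree at least $2$, and $k\le n-1=r$. This contradicts \eqref{k}.
\end{proof}

\subsection{The main theorems}
We now drop the assumption that $T_X$ is unstable. Theorems \ref{thm:gt} and \ref{thm:ss} and Propositions \ref{prop:r12} and \ref{prop:corank} give the following.

\begin{theorem}\label{thm:alln}
Let $X$ be a Moishezon manifold of dimension $n\ge3$ which is homeomorphic to $\CP^n$, or more generally which satisfies {\rm(i)--(iii)} of Proposition \ref{prop:top}. Then $-K_X$ is big, and one of the following holds.
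\begin{enumerate}
\item[(a)] $X$ is biholomorphic to $\CP^n$.
\item[(b)] $T_X$ is not semistable, and its maximal destabilizing subsheaf is a foliation with algebraic leaves whose rank $r$ satisfies $3\le r\le n-2$ and whose degree is at least $r+1$.
\end{enumerate}
\end{theorem}

Case (b) requires $n\ge5$. So we recover the theorem of Koll\'ar and Nakamura for $n=3$, and by Proposition \ref{prop:top} we obtain our main result.

\begin{theorem}\label{thm:main}
A simply connected Moishezon fourfold with the integral cohomology ring of $\CP^4$ is biholomorphic to $\CP^4$. In particular, every Moishezon manifold homeomorphic to $\CP^4$ is biholomorphic to $\CP^4$.
\end{theorem}

\begin{remark}{\em
Theorem \ref{thm:main} remains true if $X$ is only supposed to be bimeromorphic to a compact K\"ahler manifold. Indeed the Hodge decomposition and $b_2(X)=1$ give $h^{2,0}(X)=0$. So the K\"ahler manifold also has $h^{2,0}=0$ and is projective, and $X$ is Moishezon.}
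\end{remark}

\begin{remark}{\em
Proposition \ref{prop:leaf} holds in every rank. What is special to $r\le2$ in Proposition \ref{prop:r12} is that $\Lambda$ has a projective resolution on which the boundary stays effective. We do not know how to replace this when $r\ge3$. For $n=5$ the only remaining case of the conjecture is that of a foliation with three-dimensional leaves.}
\end{remark}

\end{document}
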